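\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\jet}{\mathbf{j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}

\title[Lie algebroids outside codimension three]{Analytic Singular Foliations Come from Lie Algebroids outside Codimension Three}
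\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every holomorphic or real analytic singular foliation is locally the anchor image of a finite-rank Lie algebroid outside a subset of codimension three. In particular, the question of Androulidakis and Zambon has a positive answer for all analytic singular foliations on surfaces. The bound is optimal: realization can fail along a whole line in $\R^4$. We also realize, in every dimension, all singular foliations that contain the vector fields vanishing to some fixed order at a point.
\end{abstract}

\maketitle

\section{Introduction}

The anchor of a Lie algebroid determines a singular foliation, and one would like to know which singular foliations arise in this way. Androulidakis and Zambon \cite{AZ} pointed out that a global Lie algebroid need not exist, because the number of local generators can be unbounded, and asked whether a local one always does; see also \cite{LGLR}. In this paper, we find the exact codimension in which local existence can fail for analytic foliations.

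Let $M$ be a smooth, real analytic or complex manifold, and let $\X_M$ be its sheaf of vector fields. A \emph{singular foliation} is a locally finitely generated submodule $\F\subset\X_M$ that is closed under the Lie bracket. It is not assumed to be saturated. A Lie algebroid \emph{realizes} $\F$ if the image sheaf of its anchor is $\F$. Unless stated otherwise, Lie algebroids have finite rank and the same regularity as $\F$. A realization of a real analytic foliation also realizes the smooth foliation that it generates.

\begin{question}
Is every singular foliation realized by a Lie algebroid near every point? If not, how large can the set of exceptional points be?
\end{question}

A locally free foliation is itself a Lie algebroid, integrable by a theorem of Debord \cite{De}. An analytic foliation is a torsion-free coherent sheaf, so this gives realizations outside codimension two. The difficulty begins in codimension two, and is already present at a single point of the plane. Laurent-Gengoux, Lavau, and Strobl \cite{LLS} showed that an analytic foliation always comes locally from a Lie $\infty$-algebroid, and found an obstruction to realizations of minimal rank. Recently, Davis, Hung, Ko, and Qi \cite{DHKQ} realized the foliations
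\[
\F_k=\mathcal I_0^k\,\X_{\R^n}
\]
of vector fields vanishing to order $k$ at the origin. Even the case $n=k=2$ had been posed as an open problem in \cite{LGLR}.

We obtain the following answers.
\begin{enumerate}
\item Every holomorphic or real analytic singular foliation is locally realized outside codimension three (Theorem \ref{thm:main}). On a surface there are no exceptional points at all. On a compact real analytic surface there is a global realization by an integrable Lie algebroid (Proposition \ref{prop:compact}).
\item Codimension three does occur. In every dimension $n\geq4$ there is a real analytic foliation whose exceptional set is a linear subspace of codimension three. There is also a smooth foliation on $\R^3$ that is not realized near the origin (Theorem \ref{thm:sharp}).
\item In every dimension, each smooth singular foliation with $\F_k\subset\F\subset\F_1$ is globally realized by an integrable Lie algebroid (Theorem \ref{thm:finite}). Hence no finite jet of a foliation can obstruct realization.
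\end{enumerate}

The threshold in (1) and (2) comes from depth. In codimension two, the kernel of a map of free modules is free. The stabilizer of a section in a representation of a Lie algebroid is therefore again a Lie algebroid, and we cut out an arbitrary foliation by finitely many such stabilizers. In codimension three, a Hartogs phenomenon forces a Lie algebroid that is transitive off the singular set to have only finitely many moduli. The foliations themselves can have infinitely many.

Our results do not decide the Question for analytic germs in dimension three, or for non-analytic foliations in dimensions one and two.

\section{A class of Lie algebroids in codimension two}

\subsection{Lie algebroids over a two-dimensional local ring}

Our principal result is the following.

\begin{thm}\label{thm:main}
Let $\F$ be a holomorphic or real analytic singular foliation on $M$. Every point of $M$ has a neighborhood $\Omega$, containing an analytic subset $S$ of codimension at least three, such that $\F$ is realized by a Lie algebroid near each point of $\Omega\setminus S$. In particular, if $\dim M\leq2$, then $\F$ is realized near every point.
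\end{thm}

The construction takes place at the generic point of a subvariety of codimension two. In this subsection and the next, $R$ is a regular local $\C$-algebra of dimension two, with maximal ideal $\m$ and algebraically closed residue field $K$. We are given elements $x_1,\dots,x_n\in R$ and commuting $\C$-derivations $\partial_1,\dots,\partial_n$ with
\[
\partial_ix_j=\delta_{ij},\qquad \m=(x_1,x_2).
\]
Put $T=\bigoplus_iR\partial_i$. For an $R$-module $V$, write $\bar V=V/\m V$.

A \emph{Lie algebroid over $R$} is a free module $B$ of finite rank, with a $\C$-bilinear Lie bracket and an anchor $\rho\colon B\to T$ satisfying the Leibniz rule. \emph{We require here that $\rho(B)\subset\m T$.} Then $\bar B$ is a Lie algebra over $K$. A \emph{cover} of $B$ is a surjective morphism of Lie algebroids $B'\to B$.

A \emph{representation} of $B$ is a free module $V$ of finite rank with a flat $B$-connection $\nabla$. It makes $\bar V$ a $\bar B$-module. A $\bar B$-module is \emph{accessible} if it is a subquotient of such a $\bar V$. A \emph{closed form} is an $R$-linear map $\theta\colon B\to R$ with
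\[
\theta([a,b])=\rho(a)\theta(b)-\rho(b)\theta(a).
\]
Representations and closed forms pull back along morphisms.

Since $R$ has global dimension two, the kernel of a map between free modules of finite rank is free. Consequently, for $v\in V$, the stabilizer
\begin{equation}\label{eq:stab}
\{b\in B:\nabla_bv=0\}
\end{equation}
is a Lie algebroid. Starting from this observation, we will prove:

\begin{propn}\label{prop:local}
Every involutive submodule $\F\subset\m T$ is the anchor image of a Lie algebroid over $R$.
\end{propn}

\subsection{Stabilizers, traces, and jets}

The proof needs four lemmas.

\begin{lemma}\label{lem:stab}
Let $Q$ be an accessible $\bar B$-module and $W\subset Q$ a subspace. There is a morphism of Lie algebroids $B'\to B$ with image $\{b\in B:\bar b\,W\subset W\}$.
\end{lemma}

\begin{proof}
Write $Q=W_1/W_2$ with $W_2\subset W_1\subset\bar V$ invariant. The preimage of $W$ in $W_1$ has the same stabilizer as $W$, so we may assume $Q=\bar V$. Let $N\subset V$ be the preimage of $W$. Choose $E=R^e$ and a surjection $\phi\colon E\to N$ inducing an isomorphism $\bar E\cong\bar N$.

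The module $B\oplus\End(E)$ is a Lie algebroid with anchor $\rho(b)$ and bracket
\[
[(b,\gamma),(b',\gamma')]
=\bigl([b,b'],\ \rho(b)\gamma'-\rho(b')\gamma+[\gamma,\gamma']\bigr).
\]
It acts on $E$ by $\rho(b)+\gamma$ and on $V$ by $\nabla_b$, hence on $\Hom(E,V)$. Let $B'$ be the stabilizer \eqref{eq:stab} of $\phi$:
\[
B'=\{(b,\gamma):\nabla_b\circ\phi=\phi\circ(\rho(b)+\gamma)\}.
\]
Since $E$ is free, an element $b$ lifts to $B'$ exactly when $\nabla_bN\subset N$. This is equivalent to $\bar b\,W\subset W$.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $Q$ be an accessible $\bar B$-module. After replacing $B$ by a cover, there is a closed form whose reduction modulo $\m$ is the character $\tr_Q$.
\end{lemma}

\begin{proof}
Call a linear form on $\bar B$ \emph{liftable} if it is the reduction of a closed form on some cover. For a representation $V$, the form $\tr_{\bar V}$ is liftable: take the connection form of $\det V$ in any basis. We may pass to covers repeatedly, and traces are additive. So it suffices to treat $Q=\bar V/W$ with $W$ invariant.

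In this case the morphism $B'\to B$ constructed above is a cover. It has a representation $E$ with $\bar E\cong\bar N$ as $\bar B'$-modules. There is an exact sequence of $\bar B$-modules
\[
0\longrightarrow \m V/\m N=(\m/\m^2)\otimes_KQ\longrightarrow\bar N\longrightarrow W\longrightarrow0.
\]
As $\dim\m/\m^2=2$, it gives
\[
\tr_{\bar E}=\tr_{\bar V}+\tr_Q+(\dim Q)\tr_{\m/\m^2}.
\]
The choice $V=R$, $W=0$ shows that $\tr_{\m/\m^2}$ is liftable. The same formula then shows that $\tr_Q$ is liftable.
\end{proof}

The next lemma passes from stabilizers of subspaces to arbitrary Lie subalgebras, including non-algebraic ones.

\begin{lemma}\label{lem:sub}
Let $V$ be a representation of $B$, with induced map $\sigma\colon B\to\mathfrak{gl}(\bar V)$. For every Lie $K$-subalgebra $\h\subset\mathfrak{gl}(\bar V)$, there is a morphism of Lie algebroids $B'\to B$ with image $\sigma^{-1}(\h)$.
\end{lemma}

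\begin{proof}
Let $H\subset GL(\bar V)$ be the smallest algebraic subgroup whose Lie algebra contains $\h$. It is connected. We use three classical facts, valid in characteristic zero; see \cite[\S\S5, 7]{Bo} and \cite[\S3.5]{Wa}.
\begin{enumerate}
\item[(a)] $\Lie H$ is the stabilizer of a line in a rational representation of $GL(\bar V)$.
\item[(b)] $\Lie[H,H]=[\h,\h]$.
\item[(c)] Every finite-dimensional rational representation of a closed subgroup of $GL(\bar V)$ is a subquotient of a direct sum of tensor products of $\bar V$ and $\bar V^*$.
\end{enumerate}
Such sums of tensor products are reductions of representations of $B$. By (a), (c), and Lemma \ref{lem:stab}, we may therefore assume $\sigma(B)\subset\Lie H$. By (c), every rational representation of $H$ is now accessible.

The group $H/[H,H]$ is a product of $d$ factors, each isomorphic to $\mathbb G_m$ or $\mathbb G_a$. Let
\[
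\chi=(\chi_1,\dots,\chi_d)\colon\Lie H\longrightarrow K^d
\]
be the differential of the quotient map. By (b), we have $\h=\chi^{-1}(L)$ for $L=\chi(\h)$. Define $\bar B$-modules $Q_i=Ke_i\oplus Kf_i$ by
\[
\bar b\cdot e_i=\chi_i(\sigma b)f_i,\qquad \bar b\cdot f_i=0.
\]

We claim that all the $Q_i$ are accessible after passing to a cover. If the $i$-th factor is $\mathbb G_a$, then $Q_i$ is a rational representation of $H$. If it is $\mathbb G_m$, then $\chi_i\circ\sigma$ is the character of a one-dimensional accessible module. By Lemma \ref{lem:trace}, it lifts to a closed form $\theta_i$ on a cover. The formulas
\[
\nabla_be_i=\theta_i(b)f_i,\qquad\nabla_bf_i=0
\]
then define a representation of rank two with reduction $Q_i$. This proves the claim.

Let $W\subset\bigoplus_iQ_i$ be spanned by $\sum_ie_i$ and the vectors $\sum_il_if_i$ with $l\in L$. Then $\bar b$ preserves $W$ exactly when $\chi(\sigma b)\in L$, that is, when $\sigma b\in\h$. Lemma \ref{lem:stab} finishes the proof.
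\end{proof}

\begin{lemma}\label{lem:jet}
Let $s\geq1$, and let $\G$ be an involutive submodule of $T$ with
\[
\m\rho(B)+\m^{s+1}T\subset\G\subset\rho(B).
\]
Then $\G$ is the anchor image of a Lie algebroid over $R$.
\end{lemma}

\begin{proof}
We use the standard jet prolongation, whose construction involves only the derivations $\partial_i$. Put
\[
V=R[\xi_1,\dots,\xi_n]/(\xi)^{s+1},\qquad
\jet f=\sum_{|\alpha|\leq s}\frac{\partial^\alpha f}{\alpha!}\,\xi^\alpha .
\]
Let $J^sB=V\otimes_{\jet}B$ be the module of $s$-jets of $B$. It is free over $R$ and spanned by the elements $\jet b=1\otimes b$. It is a Lie algebroid, with representation $V$, determined by
\[
\rho(\jet b)=\rho(b),\qquad
[\jet a,\jet b]=\jet[a,b],\qquad
\nabla_{\jet b}\,\jet f=\jet(\rho(b)f).
\]
Let $\sigma\colon J^sB\to\mathfrak{gl}(\bar V)$ be the induced map. We claim that $\rho(\ker\sigma)\subset\G$.

Let $a=\sum_\mu g_\mu\,\jet b_\mu\in\ker\sigma$, and put $X_\mu=\rho(b_\mu)$. Applying $\nabla_a$ to $\jet x_i$ gives
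\begin{equation}\label{eq:jetzero}
\sum_\mu g_\mu\,\partial^\alpha(X_\mu x_i)\in\m
\qquad\text{for all $i$ and all }|\alpha|\leq s.
\end{equation}
Reduce $\jet$ modulo $\m$ and set $\xi_3=\dots=\xi_n=0$. This gives a ring homomorphism
\[
\tau\colon R/\m^{s+1}\longrightarrow K[\xi_1,\xi_2]/(\xi)^{s+1}.
\]
It is the identity on residue fields and sends $x_1,x_2$ to $\xi_1,\xi_2$, so it is an isomorphism. Choose $c_\mu\in R$ with $\tau(c_\mu)$ equal to the constant $\bar g_\mu$. Then $g_\mu-c_\mu\in\m$, and \eqref{eq:jetzero} gives $\sum_\mu c_\mu X_\mu\in\m^{s+1}T$. Therefore
\[
\rho(a)=\sum_\mu(g_\mu-c_\mu)X_\mu+\sum_\mu c_\mu X_\mu\in\G,
\]
as claimed.

The image $\h=\sigma(\rho^{-1}\G)$ is a Lie $K$-subalgebra of $\mathfrak{gl}(\bar V)$, and the claim gives $\sigma^{-1}(\h)=\rho^{-1}\G$. Now apply Lemma \ref{lem:sub} to $J^sB$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
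Since $\F\subset\m T$, the modules $\G_s=\F+\m^sT$ are involutive for $s\geq1$. The first one, $\G_1=\m T$, is realized by the action algebroid of the Lie algebra spanned by the $x_1\partial_i$ and $x_2\partial_i$. Moreover,
\[
\m\G_s+\m^{s+1}T\subset\G_{s+1}\subset\G_s.
\]
By Lemma \ref{lem:jet} and induction, every $\G_s$ is the anchor image of a Lie algebroid $B_s$.

Consider the involutive module
\[
\F'=T\cap\F[x_1^{-1}]\cap\F[x_2^{-1}].
\]
The quotient $\F'/\F$ is the $\m$-torsion submodule of $T/\F$, so it has finite length. By the Artin--Rees lemma, $\F'\cap\m^sT\subset\F$ for large $s$, and then $\G_s\cap\F'=\F$.

A submodule of $T/\F'$ has no $\m$-torsion, so it has projective dimension at most one by the Auslander--Buchsbaum formula. Hence
\[
A=\ker(B_s\to T/\F')
\]
is free. It is closed under the bracket, and $\rho(A)=\G_s\cap\F'=\F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

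We will use the splitting theorem \cite{AS,LGLR} in the following form. Let $\Sigma$ be a submanifold transverse to $\F$ at $q$, and let $\F_\Sigma$ consist of the restrictions to $\Sigma$ of the sections of $\F$ tangent to $\Sigma$. Then, near $q$, the foliation $\F$ is isomorphic to the product of $\F_\Sigma$ with the full tangent sheaf of a ball.

\begin{proof}
Suppose first that $\F$ is holomorphic. Choose a small closed coordinate polydisc $\Delta$ around the given point, and let $\OO$ be the ring of functions holomorphic near $\Delta$. This is a regular Noetherian domain \cite{Fr}, whose maximal ideals are the points of $\Delta$. The sections of $\F$ near $\Delta$ form an involutive submodule $F\subset\bigoplus_i\OO\partial_i$, which generates every stalk.

Call a prime $\p\subset\OO$ \emph{good} if there is $g\notin\p$ such that $\F$ is realized near every $q\in\Delta$ with $g(q)\neq0$. The good primes form an open subset of $\Spec\OO$. It suffices to show that every prime of height at most two is good, for then the complement defines the required set $S$.

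If $\p$ has height at most one, then $F_\p$ is free. Thus $F[g^{-1}]$ is free for some $g\notin\p$, and $\p$ is good.

Let $\p$ have height two. Let $\ell$ be the dimension of the span of $F$ in $\kappa(\p)^n$, where $\kappa(\p)$ is the residue field. After permuting coordinates, there are $X_1,\dots,X_\ell\in F_\p$ with $X_ix_j=\delta_{ij}$ for $i,j\leq\ell$. The module
\[
F^v=\{X\in F:Xx_1=\dots=Xx_\ell=0\}
\]
is involutive, the coefficients of its elements lie in $\p$, and
\begin{equation}\label{eq:split}
F_\p=F^v_\p\oplus\OO_\p X_1\oplus\dots\oplus\OO_\p X_\ell.
\end{equation}

Let $R$ be the strict henselization of $\OO_\p$. It is regular of dimension two, its residue field is algebraically closed, and the $\partial_i$ extend uniquely to it. By the Jacobian criterion \cite[\S30]{Ma}, two generators of $\p\OO_\p$ have independent differentials modulo $\p$. Together with $n-2$ of the $x_i$, they form a coordinate system whose dual frame is a commuting basis of $\bigoplus_iR\partial_i$. Thus Proposition \ref{prop:local} applies, and $R\otimes F^v$ is the anchor image of a Lie algebroid over $R$.

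This Lie algebroid, and the equality of its anchor image with $R\otimes F^v$, are described by finitely many elements of $R$ and finitely many identities. They are therefore defined over an \'etale $\OO$-algebra $\OO'$ mapping to $R$. The image of $\Spec\OO'$ in $\Spec\OO$ is open and contains $\p$. Choose $g\notin\p$ such that this image contains $\{g\neq0\}$ and \eqref{eq:split} holds over $\OO[g^{-1}]$.

Let $q\in\Delta$ with $g(q)\neq0$. The implicit function theorem gives an $\OO$-algebra homomorphism $\OO'\to\OO_{M,q}$, which commutes with the $\partial_i$. We obtain a holomorphic Lie algebroid $A$ near $q$ that realizes the foliation generated by $F^v$. Its anchor is tangent to the slice
\[
\Sigma=\{x_j=x_j(q):j\leq\ell\}.
\]
By \eqref{eq:split}, this slice is transverse to $\F$, and $A|_\Sigma$ realizes $\F_\Sigma$. By the splitting theorem, $A|_\Sigma\times T\C^\ell$ realizes $\F$ near $q$. So $\p$ is good.

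Now let $\F$ be real analytic, and apply the above to its complexification. Enlarge $S$ by the locus where the complexified sheaf has projective dimension at least two. This locus has codimension at least three, since the sheaf is torsion-free. At a real point $q\notin S$, we have a holomorphic germ $A$ with anchor image $\F_q\oplus i\F_q$. The real Lie subalgebra
\[
A'=\rho^{-1}(\F_q)=\ker\bigl(\operatorname{Im}\rho\colon A\to\F_q\bigr)
\]
satisfies $\rho(A')=\F_q$. Over the ring of real analytic germs, $A$ is free and $\F_q$ has projective dimension at most one. Hence $A'$ is free, and it realizes $\F$ near $q$.
\end{proof}

\subsection{Compact surfaces}

On a surface the singular points are isolated, and one stabilizer suffices to treat all of them at once.

\begin{propn}\label{prop:compact}
Every real analytic singular foliation $\F$ on a compact surface $M$ is globally realized by an integrable Lie algebroid.
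\end{propn}

\begin{proof}
Write $\OO$ for the sheaf of analytic functions. The double dual $\F'\subset\X_M$ of $\F$ is locally free. Its stalks are the saturations used in the proof of Proposition \ref{prop:local}, so it is involutive and $\F'/\F$ has finite support $P$. The foliation $\F$ vanishes on $P$, since the splitting theorem shows that it is free wherever it does not vanish. Choose a power $J$ of the ideal of $P$ with $\F'\cap J\X_M\subset\F$.

Cartan's Theorems A and B hold on $M$ by \cite{Gr}. Thus $\F$ is generated by global sections. We can also choose column vectors $w,u$ of global functions such that $w$ gives a basis of $\Gamma(\OO/J)$ and $u$ generates $J$. Let $\h$ be the Lie algebra of constant matrices $\eta$ such that $Yw\equiv\eta w\pmod J$ for some $Y\in\Gamma(\F)$. Let $\mathfrak g\subset\mathfrak{gl}_m(\R)$ consist of the block matrices
\[
\begin{pmatrix}\eta&\beta\\0&\gamma\end{pmatrix},
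\qquad \eta\in\h,\quad\beta,\gamma\text{ arbitrary}.
\]
The Lie algebroid $\F'\oplus(\OO\otimes\mathfrak g)$ acts on $\OO^m$, with $(X,\zeta)$ acting as $X+\zeta$. The stabilizer $A$ of the section $(w,u)$ is a kernel of a map of vector bundles on a surface. It is therefore locally free, and is a Lie algebroid.

Every section of $\F$ lifts locally to $A$, and $\rho(A)\subset\F'=\F$ outside $P$. Let $(X,\zeta)\in A_p$ with $p\in P$. By the definition of $\mathfrak g$, there is $Y\in\F_p$ such that $X-Y$ maps the entries of $w$ and $u$ into $J$. It then maps every germ into $J$, so $X-Y\in\F'\cap J\X_M\subset\F$. Thus $A$ realizes $\F$.

Finally, the representation $\OO^m$ makes $A$ act on the frame bundle $M\times GL_m(\R)$. The anchor of the resulting action algebroid is injective on a dense open set, so that algebroid is integrable \cite{De}. The principal action of $GL_m(\R)$ lifts to its source-simply connected groupoid, and the quotient integrates $A$.
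\end{proof}

\section{Foliations of finite codimension}

At an isolated singular point of an otherwise transitive foliation, there is a construction in every dimension. As in \cite{DHKQ}, surplus tensor slots in the bracket are evaluated at the base point. Here the slots are ordered, which is what allows arbitrary lower-order terms.

\begin{thm}\label{thm:finite}
Let $\F$ be a smooth singular foliation on $\R^n$ with $\F_k\subset\F\subset\F_1$. Then $\F$ is globally realized by an integrable Lie algebroid of rank
\[
n(n+n^2+\dots+n^k)-\dim(\F_1/\F).
\]
\end{thm}

\begin{proof}
Let $\Lambda=\R\langle t_1,\dots,t_n\rangle$ be the free associative algebra. A derivation $D$ of $\Lambda$ is freely determined by the elements $Dt_i$, and it induces a polynomial vector field $\bar D$ on $\R^n$. Put
\[
\mathfrak f=\{D\in\Der(\Lambda):\bar D\in\F\}.
\]
This is a Lie algebra. By Taylor's formula, its image generates $\F$. Write $C=C^\infty(\R^n)$, and let $L=C\otimes\mathfrak f$ be the action algebroid, which has infinite rank.

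The algebroid $L$ acts on $\Lambda_C=C\otimes\Lambda$ by the derivations
\[
\nabla_{f\otimes D}(g\otimes w)=f\bar D(g)\otimes w+fg\otimes Dw.
\]
The map $a\mapsto(\nabla_at_i)_i$ embeds $L$ in $\Lambda_C^n$, and
\begin{equation}\label{eq:ncbracket}
\nabla_{[a,b]}t_i=\nabla_a(\nabla_bt_i)-\nabla_b(\nabla_at_i).
\end{equation}
Two ideals of $\Lambda_C$ are invariant. The first is $\mathfrak a=(t_1,\dots,t_n)$, because $\F\subset\F_1$. The second is the kernel $\mathfrak b$ of the equivariant evaluation map $\Lambda_C\to C$, $t_i\mapsto x_i$. Hence the two-sided ideal
\[
J=\mathfrak a^k\mathfrak b
\]
is invariant. With $w$ running over the words of length $k$, we have
\[
\mathfrak a^k=\bigoplus_w w\Lambda_C,\qquad J=\bigoplus_w w\,\mathfrak b.
\]
Therefore $W=\Lambda_C/J$ is free over $C$, with basis the words of length at most $k$.

Since $\F_k\subset\F$, the module $L$ contains $(\mathfrak a^k)^{\oplus n}$, and hence $\mathcal J=J^{\oplus n}$. If $b\in\mathcal J$, then $\rho(b)=0$ because $J\subset\mathfrak b$. So $\nabla_b$ is a $C$-linear derivation that maps the generators, and thus all of $\Lambda_C$, into $J$. By \eqref{eq:ncbracket}, $\mathcal J$ is a Lie ideal.

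The quotient $A=L/\mathcal J$ realizes $\F$. It is the free submodule of $W^n$ spanned by the $D\in\mathfrak f$ whose components have degree at most $k$, which gives the stated rank. It acts on $W$, and the resulting map to the Atiyah algebroid of $W$ is fibrewise injective, since $a$ is recovered from the elements $\nabla_at_i\in W$. A subalgebroid of an integrable Lie algebroid is integrable \cite{MM}.
\end{proof}

\begin{cor}
Let $\G$ be a smooth singular foliation on $\R^n$ that vanishes at the origin. For every $k\geq1$, some Lie algebroid realizes a foliation that agrees with $\G$ modulo $\F_k$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:finite} to $\G+\F_k$.
\end{proof}

\section{Example: Failure in codimension three}

For any finitely generated ideal $I$ of functions, $I\X_M$ is a singular foliation. Our examples are of this form. Let $y_1,y_2,y_3$ be three of the coordinates, and let $t_1,\dots,t_d$ be functions of the remaining ones. Put
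\begin{equation}\label{eq:ideal}
g=y_1(y_1-y_2)(y_1+y_2)\prod_{i=1}^d(y_1-t_iy_2),
\qquad I=(g,\ y_2^{d+4},\ y_3).
\end{equation}
The foliation $I\X_M$ is transitive outside $\{y=0\}$. The use of cross-ratios as transcendental moduli goes back to Whitney \cite{Wh}.

\begin{thm}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item For every $n\geq4$, there is a real analytic singular foliation on $\R^n$, transitive outside a linear subspace $Z$ of codimension three, that is not realized near any point of $Z$, even by a smooth Lie algebroid.
\item There is a smooth singular foliation on $\R^3$, generated by nine vector fields, that is not realized near the origin.
\end{enumerate}
\end{thm}

The obstruction is formal. Let
\[
R=\R[[y_1,y_2,y_3,z_1,\dots,z_m]],\qquad m\geq0,
\]
and let $T=\Der_\R(R)$. Lie algebroids over $R$ are free modules of finite rank, with no vanishing condition on the anchor. Every derivation $\delta\in\Der_\Q(\R)$ of the ground field acts on $R$ coefficientwise. We measure moduli by the Kodaira--Spencer classes of these derivations. Say that $\delta$ \emph{extends to a symmetry} of $\F\subset T$ if $[\delta+Y,\F]\subset\F$ for some $Y\in T$.

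\begin{lemma}\label{lem:moduli}
Let $A$ be a Lie algebroid of rank $r$ over $R$ whose anchor is surjective on $U=\Spec R\setminus\{y=0\}$. Then there is a real subspace of $\Der_\Q(\R)$, of codimension at most $r^3$, all of whose elements extend to symmetries of $\rho(A)$.
\end{lemma}

\begin{proof}
Let $C^p$ be the module of $\R$-linear derivations of degree $p$ of $\bigwedge A^*$. It is free of finite rank, and it vanishes for $p<-1$. With the differential $[d_A,\cdot\,]$, where $d_A$ is the Chevalley--Eilenberg differential, this is the deformation complex of Crainic and Moerdijk \cite{CM}, shifted by one. We first prove that
\begin{equation}\label{eq:bound}
\dim_\R H^1(C)\leq r^3.
\end{equation}

The complex $C$ localizes. We compute hypercohomology on $U$ using the affine cover by the three sets $\{y_i\neq0\}$. We have
\[
H^0(U,\OO)=R,\qquad H^1(U,\OO)=0,\qquad
H^2(U,\OO)=\bigoplus_{a_1,a_2,a_3\geq1}\R[[z]]\,y^{-a}.
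\]
The cone of the map from $C$ to its \v Cech complex is therefore quasi-isomorphic to $H^2(U,C^\bullet)[-2]$, which lies in degrees at least one. It follows that
\begin{equation}\label{eq:hartogs}
H^1(C)\hookrightarrow\HH^1(U,C).
\end{equation}
The same argument applies to the de Rham complex $\Omega^\bullet=\bigwedge^\bullet T^*$. The formal Poincar\'e lemma and the injectivity of $\partial/\partial y_1$ on $H^2(U,\OO)$ then give
\begin{equation}\label{eq:derham}
\HH^0(U,\Omega^\bullet)=\R,\qquad
\HH^1(U,\Omega^\bullet)=\HH^2(U,\Omega^\bullet)=0.
\end{equation}

On $U$, the kernel $\kk$ of the anchor is a bundle of Lie algebras. The derivations $\omega\,\iota_\kappa$, with $\omega\in\bigwedge A^*$ and $\kappa\in\kk$, span a subcomplex of $C$. It is the shifted Chevalley--Eilenberg complex $C(A;\kk)[1]$. The quotient has terms
\[
\bigl(\textstyle\bigwedge^{p+1}A^*\otimes T\bigr)\oplus\bigl(\bigwedge^pA^*\otimes T\bigr).
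\]
Its differential maps the first summand by $\pm\mathrm{id}$ to the second summand in the next degree, so the quotient is acyclic. The Hochschild--Serre filtration of $C(A;\kk)$ thus gives a spectral sequence
\[
E_2^{p,q}=\HH^p(U,\Omega^\bullet\otimes\mathcal H^q)
\ \Longrightarrow\ \HH^{p+q-1}(U,C),
\]
where $\mathcal H^q=\mathcal H^q(\kk;\kk)$ is a coherent sheaf on $U$ with a flat $T$-connection.

The Fitting ideals of $\mathcal H^q$ are stable under $T$, so they are zero or the unit ideal. Hence $\mathcal H^q$ is locally free. As the complement of $U$ has codimension at least two, $H^0(U,\mathcal H^q)$ is a finitely generated $R$-module. A finitely generated module with a flat connection over a real power series ring has a basis of flat sections \cite[\S8]{Ka}. So $\mathcal H^q$ is a trivial flat bundle. By \eqref{eq:derham}, only $E_2^{0,2}$ contributes to $\HH^1(U,C)$, and its dimension is $\operatorname{rank}\mathcal H^2\leq r^3$. Together with \eqref{eq:hartogs}, this proves \eqref{eq:bound}.

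Extend each $\delta\in\Der_\Q(\R)$ to $\bigwedge A^*$ by letting it kill a fixed basis of $A^*$. Then $[d_A,\delta]$ is an $\R$-linear derivation and a cocycle in $C^1$, and it depends $\R$-linearly on $\delta$. By \eqref{eq:bound}, its class vanishes for all $\delta$ in a subspace of codimension at most $r^3$.

For such a $\delta$, there is $D\in C^0$ such that $\delta+D$ commutes with $d_A$. Put $Y=D|_R$. For $a\in A$, the commutator $[\delta+D,\iota_a]$ is $R$-linear of degree $-1$, so it equals $\iota_{a'}$ for some $a'\in A$. Hence
\[
[\delta+D,[d_A,\iota_a]]=[d_A,\iota_{a'}].
\]
Restricting to $R$ gives $[\delta+Y,\rho(a)]=\rho(a')$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $I\subset R$ be given by \eqref{eq:ideal}, with $t_i\in R_0=\R[[z]]$. If $D=\delta+Y$ satisfies $[D,IT]\subset IT$, then $D$ preserves $\mathfrak n=(y_1,y_2,y_3)$, and the induced derivation $\bar D$ of $R/\mathfrak n=R_0$ kills every $t_i$.
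\end{lemma}

\begin{proof}
The ideal $I$ is generated by the functions $Xf$ with $X\in IT$ and $f\in R$, so $D$ preserves it. In characteristic zero, $D$ then preserves its radical $\mathfrak n$. It therefore acts on $\operatorname{gr}_{\mathfrak n}R=R_0[y_1,y_2,y_3]$, preserving degrees and the initial ideal of $I$. This initial ideal has the homogeneous generators \eqref{eq:ideal}.

Its part of degree one is $R_0y_3$, so $D$ acts on the quotient $R_0[y_1,y_2]$. There its part of degree $d+3$ is $R_0g$, so $Dg\in R_0g$. Over the fraction field of $R_0$, each linear factor $l$ of $g$ must then divide $Dl$. The factors $y_1$ and $y_1\pm y_2$ force $Dy_1=\mu y_1$ and $Dy_2=\mu y_2$ for a single scalar $\mu$. Consequently,
\[
D(y_1-t_iy_2)=\mu(y_1-t_iy_2)-\bar D(t_i)\,y_2,
\]
and divisibility by $y_1-t_iy_2$ gives $\bar D(t_i)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
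Taking Taylor series turns a smooth realization of $I\X_M$ near a point of $\{y=0\}$ into a Lie algebroid over $R$ of the same rank, with anchor image $IT$. Lemma \ref{lem:moduli} applies to it. We will also use that derivations of $\R$ can be prescribed arbitrarily on any set that is algebraically independent over $\Q$.

(1) Choose an entire function $\lambda$, real on $\R$, such that for each $q\in\Q$ the numbers $\lambda^{(j)}(q)$, $j\geq0$, are algebraically independent over $\Q$. Such functions exist by Baire's theorem: each of the countably many possible relations defines a closed, nowhere dense subset of the Fr\'echet space of real entire functions. In \eqref{eq:ideal}, take $m=n-3$ and
\[
d=2,\qquad t_1=z_1,\qquad t_2=\lambda(z_1).
\]

Suppose that $I\X_{\R^n}$ is realized near a point of $Z=\{y=0\}$. It is then realized near a point $(0,q_1,\dots,q_m)$ with rational coordinates, and we expand in $y$ and $z-q$. By Lemma \ref{lem:moduli}, some $\delta$ that does not kill all the numbers $\lambda^{(j)}(q_1)$ extends to a symmetry of $IT$. Write
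\[
\bar D=\delta+\sum_ia_i\,\partial/\partial z_i.
\]
Since $q_1$ is rational, $\delta z_1=0$. By Lemma \ref{lem:cross}, we have $a_1=\bar Dz_1=0$, and then $\delta\lambda=\bar D\lambda=0$. Thus $\delta$ kills every $\lambda^{(j)}(q_1)$, a contradiction.

(2) Take $m=0$, and let $t_1,\dots,t_d$ be algebraically independent real numbers. Now $\bar D=\delta$. The derivations that kill all the $t_i$ form a subspace of codimension $d$. By Lemmas \ref{lem:moduli} and \ref{lem:cross}, any realization of $I\X_{\R^3}$ near the origin has rank $r$ with
\begin{equation}\label{eq:rank}
r^3\geq d.
\end{equation}

Let $f^{(d)}\colon\R^3\to\R^3$ be the triple of generators in \eqref{eq:ideal}. Choose disjoint balls with centers $p_d\to0$, and bump functions $\chi_d$ supported in these balls and equal to $1$ near $p_d$. For sufficiently small $\epsilon_d>0$, the map
\[
(f_1,f_2,f_3)=\sum_{d\geq1}\epsilon_d\,\chi_d\,f^{(d)}(\,\cdot-p_d)
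\]
is smooth. The nine vector fields $f_i\,\partial/\partial y_j$ generate a singular foliation. A realization near the origin would restrict to realizations of one fixed rank near $p_d$ for all large $d$. This contradicts \eqref{eq:rank}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} I. Androulidakis and G. Skandalis, \emph{The holonomy groupoid of a singular foliation}, J. Reine Angew. Math. \textbf{626} (2009), 1--37.

\bibitem{AZ} I. Androulidakis and M. Zambon, \emph{Smoothness of holonomy covers for singular foliations and essential isotropy}, Math. Z. \textbf{275} (2013).

\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{CM} M. Crainic and I. Moerdijk, \emph{Deformations of Lie brackets: cohomological aspects}, J. Eur. Math. Soc. \textbf{10} (2008).

\bibitem{DHKQ} A. Davis, C.-Y. Hung, S. Ko, and K. Qi, \emph{Finite-rank Lie algebroids for singular foliations of prescribed vanishing order}, arXiv:2608.07351.

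\bibitem{De} C. Debord, \emph{Holonomy groupoids of singular foliations}, J. Differential Geom. \textbf{58} (2001).

\bibitem{Fr} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967).

\bibitem{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958).

\bibitem{Ka} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem{LLS} C. Laurent-Gengoux, S. Lavau, and T. Strobl, \emph{The universal Lie $\infty$-algebroid of a singular foliation}, Doc. Math. \textbf{25} (2020); arXiv:1806.00475.

\bibitem{LGLR} C. Laurent-Gengoux, R. Louis, and L. Ryvkin, \emph{An invitation to singular foliations}, arXiv:2407.14932.

\bibitem{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{MM} I. Moerdijk and J. Mr\v cun, \emph{On integrability of infinitesimal actions}, Amer. J. Math. \textbf{124} (2002).

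\bibitem{Wa} W. Waterhouse, \emph{Introduction to affine group schemes}, Springer, 1979.

\bibitem{Wh} H. Whitney, \emph{Local properties of analytic varieties}, in Differential and Combinatorial Topology, Princeton University Press, 1965.

\end{thebibliography}

\end{document}
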